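\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{keylemma}[theorem]{Key lemma}
\newtheorem{observation}[theorem]{Observation}
\numberwithin{equation}{section}

\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\Int}{int}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\sd}{\mathbin{\triangle}}

\begin{document}
\title{Amenable covers without closed minimal hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An infinite amenable cover of a closed Riemannian manifold of dimension at most 7 contains a closed minimal hypersurface unless it is foliated by area-minimizing hypersurfaces.
If the cover has a nonzero $\ell^2$-Betti number, then such a hypersurface exists for every metric.
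\end{abstract}

\section{Introduction}

\begin{theorem}\label{thm:main}
Let $X$ be an infinite regular cover of a closed Riemannian $n$-manifold $M$, where $2\le n\le 7$.
Suppose that the deck group $\Gamma$ is amenable.
Then exactly one of the following holds:
$X$ contains a closed minimal hypersurface,
or $X$ has a minimizing foliation with noncompact leaves.
\end{theorem}

Here a \emph{minimizing foliation} is a nested family of sets whose boundaries are area-minimizing and cover $X$; its \emph{leaves} are the components of these boundaries.
Manifolds and covers are connected.
Closed minimal hypersurfaces may be immersed, but the ones we construct are embedded, two-sided, and stable.

Which noncompact manifolds contain a closed minimal hypersurface?
Mikhael Gromov \cite{gromov} proved that if a manifold of bounded geometry contains none, then its compact domains carry singular strictly mean convex foliations; see also the paper of Antoine Song \cite[2.1]{song}.
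Covers of closed manifolds are basic examples in both papers.
To our knowledge, the problem of deciding which covers fall on which side of this alternative has remained open.
Minimizing in a homology class gives nothing if the cover is simply connected and has one end.
The min-max theorems of Rafael Montezuma \cite{montezuma} and of Gregory Chambers and Yevgeny Liokumovich \cite{chambers-liokumovich} need a special domain to start from: a mean concave one, or one whose boundary is much smaller than its width.

On tori, minimal foliations survive smooth perturbations of a flat metric by a theorem of J\"urgen Moser \cite{moser}, while Victor Bangert \cite{bangert} showed that other metrics have none.
For the universal cover of the 2-torus, Theorem~\ref{thm:main} is due to Anton Petrunin \cite{petrunin}, who also proves that the foliation can be chosen periodic.
We have found no other one-ended case in the literature.

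\begin{corollary}\label{cor:main}
In the setting of \ref{thm:main}, assume that $\Gamma$ is not virtually cyclic.
\begin{enumerate}
\item[(a)] If $X$ contains one closed minimal hypersurface, then it is exhausted by compact domains $D_1\subset D_2\subset\dots$ with stable minimal boundaries such that $\operatorname{area}\partial D_i/\operatorname{vol}D_i\to0$.
\item[(b)] The smooth metrics on $M$ for which this happens form a $C^0$-open and $C^0$-dense set.
\item[(c)] This happens for every metric on $M$ if the cover has a nonzero $\ell^2$-Betti number; in particular, if $\chi(M)\ne0$.
\end{enumerate}
\end{corollary}

For instance, the universal cover of $\mathbb{T}^4\#\mathbb{CP}^2$ has no homology in degree 3, yet it contains closed stable minimal hypersurfaces for every metric on the base.
Exhaustions with mean convex boundaries exist for all the covers in the corollary \cite{gromov}.
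Conditions for exhaustions with minimal boundaries were recently studied by Anushree Das \cite{das}; part (a) and the theorem give a necessary and sufficient one for these covers.

All of this comes from a statement that needs no group.
Write $|E|$ for the volume of a set and $P(E)$ for its perimeter.
A bounded set $D$ of finite perimeter is called \emph{$\delta$-pinned} if $P(G)\ge P(D)$ whenever $|G\sd D|<\delta$.
For $n\le7$, the boundary of such a set is a closed stable minimal hypersurface, possibly empty or disconnected.

\begin{theorem}\label{thm:main+}
Let $X$ be a complete Riemannian $n$-manifold of bounded geometry, $n\ge2$.
\begin{enumerate}
\item[(a)] Suppose that no pointed limit of $X$ has a minimizing foliation.
Then there are $\delta>0$ and $C$ such that for every bounded set $F$ of finite perimeter there is a $\delta$-pinned set $D$ with
\[P(D)\le P(F)\quad\text{and}\quad |D\sd F|\le C\cdot P(F).\]
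\item[(b)] Suppose that $n\le 7$ and $X$ has a minimizing foliation.
Then the image of every connected closed minimal hypersurface is a leaf.
If some leaf $L$ is compact, then $X$ is homeomorphic to $L\times\RR$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of \ref{thm:main} modulo \ref{thm:main+}]
By (b), the two cases exclude each other.

Suppose that $X$ has no closed minimal hypersurface.
Every pointed limit of $X$ is isometric to $X$.
Since $\Gamma$ is amenable, there are bounded sets $F$ with arbitrarily small ratio $P(F)/|F|$ \cite{brooks}.
If $X$ had no minimizing foliation, then (a) would give a pinned set of positive volume, and its boundary would be a closed minimal hypersurface.
So the foliation exists, and none of its leaves is compact.
\end{proof}

William Feldman and Peter Morfe \cite{feldman-morfe} built special periodic metrics on the plane in which curvature flow is stuck near large domains of any shape.
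Part (a) says that, if nearness is measured by volume, only a foliation can keep local minimizers from taking every shape.

To prove (a), we shrink $F$ by a sequence of minimizations, in the spirit of Frederick Almgren, Jean Taylor, and Lihe Wang \cite{atw}.
Such schemes are known to preserve outward minimization \cite{de-philippis-laux}, a property that Brian White \cite{white} used to study mean convex flows.
Now, if a domain is foliated by smooth mean convex hypersurfaces, then the integral of their mean curvature over the domain is at most its perimeter.
So in a domain of much larger volume, most leaves are nearly minimal.
Observation~\ref{obs:excess} is a version of this remark that requires no smoothness.

\section{Preliminaries}\label{sec:prelim}

The facts about perimeter listed below are standard; see \cite{giusti,maggi,simon}.

\paragraph{Bounded geometry.}
This means that the injectivity radius is bounded away from zero, and the curvature tensor and each of its covariant derivatives are bounded.
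For any points $p_i\in X$, a subsequence of $(X,p_i)$ converges smoothly to a manifold of bounded geometry, called a \emph{pointed limit} of $X$.
We view such a sequence as one manifold with metrics $g_i\to g$ that are defined on larger and larger domains.

\paragraph{Regions.}
A \emph{region} is a set of locally finite perimeter, considered up to null sets.
Convergence of regions is understood in $L^1_{\mathrm{loc}}$.
The interior $\Int E$ consists of the points that have a neighborhood almost entirely in $E$.
The boundary $\partial E$ consists of the points interior to neither $E$ nor $X\setminus E$, and $\bar E=\Int E\cup\partial E$.

Denote by $P(E,U)$ the perimeter of $E$ in an open set $U$.
It depends only on $E\cap U$, is lower semicontinuous, and does not change if $E$ is replaced by its complement.
A sequence of regions with locally bounded perimeters has a convergent subsequence.
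For any two regions,
\begin{equation}\label{eq:sub}
P(A\cap B)+P(A\cup B)\le P(A)+P(B).
\end{equation}
For every $R$ there is a constant $c$ such that
\begin{equation}\label{eq:poincare}
\min\{\,|B\cap E|,\ |B\setminus E|\,\}\le c\cdot P(E,2B)
\end{equation}
for every region $E$ and every ball $B$ of radius $R$ \cite{buser}.
Balls are open, and $2B$ is the concentric ball of twice the radius.

\paragraph{Minimizers.}
The \emph{excess} of $E$ in a bounded open set $U$ is
\[\ex(E,U)=\sup\{\,P(E,U)-P(G,U) : G\sd E\Subset U\,\}.\]
It is nondecreasing in $U$.
A \emph{minimizer} is a region with zero excess in every ball; $\varnothing$ and $X$ are included.
We use three properties.

\textit{Density.}
If $x\in\partial E$ and $E$ has zero excess in $B=B(x,\rho)$, then $|B\cap E|$, $|B\setminus E|$, and $P(E,B)$ are bounded below by a positive constant that depends only on $X$ and $\rho$.

\textit{Compactness.}
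Suppose that $g_i\to g$ locally uniformly, and the $g_i$-excess of $E_i$ in each fixed ball tends to zero.
Then a subsequence of $E_i$ converges to a $g$-minimizer.
(Cutting a domain out of $E_i$ gives local bounds on the perimeter, and a competitor for the limit can be pasted into $E_i$ at a vanishing cost.)

\textit{Regularity.}
Let $n\le7$.
If $\ex(E,U)=0$, then $\partial E\cap U$ is a smooth embedded minimal hypersurface.
If minimizers converge, then their boundaries converge smoothly with multiplicity one.
By compactness, near each of its points the boundary of a minimizer is a single graph in normal coordinates; the size of the neighborhood and the $C^2$-bound depend only on $X$.

\paragraph{Foliations.}
A family of regions is \emph{nested} if, of any two members, one contains the other.
Thus a minimizing foliation is a nested family of minimizers whose boundaries cover the manifold.

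\begin{lemma}\label{lem:limit}
Let $(X,g)$ have bounded geometry, and let $g_i\to g$ locally uniformly.
Suppose that $\cE_i$ are nested families of regions such that, for each ball $B$,
\[\sup_{E\in\cE_i}\ex_{g_i}(E,B)\to0
\quad\text{and}\quad
\inf_{E\in\cE_i}\bigl|\,|E\cap B|-\tfrac12|B|\,\bigr|\to0.\]
Then $(X,g)$ has a minimizing foliation.
\end{lemma}

\begin{proof}
Fix a countable base of balls.
For each ball $B$ in it, choose $E_{B,i}\in\cE_i$ with $|E_{B,i}\cap B|\to\tfrac12|B|$.
Along a diagonal subsequence, each $E_{B,i}$ converges to a minimizer $E_B$.
It fills half of $B$, so $\partial E_B$ meets $B$.

Let $\cE$ be the closure of the family $\{E_B\}$.
It consists of minimizers.
It is nested, since the relation ``one of the two regions contains the other'' passes to limits.
Given a point $x$, let $B$ shrink to $x$, and take a subsequential limit $E$ of the regions $E_B$.
By the density estimate, $x\in\partial E$.
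\end{proof}

For the rest of this section, $n\le7$ and $\cE$ is a minimizing foliation.
If the boundaries of two members pass through $x$, then one lies on one side of the other.
By the strong maximum principle, their components through $x$ coincide.
Near any point, the leaves are disjoint graphs that fill a neighborhood; so they do form a foliation.

We can and will assume that $\cE$ is closed and contains $\varnothing$ and $X$.
Then it contains the (essential) union and intersection of any subfamily, since these are limits of monotone sequences.

The family $\cE$ has \emph{no gaps}: between members $E'\subsetneq E$ there is a third one.
Indeed, take a member whose boundary passes through a point of $\Int E\setminus\bar E'$.
It follows that every nonempty member is the limit of an increasing sequence of strictly smaller members.
It also follows that, for any ball $B$, the function $E\mapsto|E\cap B|$ on $\cE$ takes all values from $0$ to $|B|$.

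\begin{proof}[Proof of \ref{thm:main+}(b)]
Let $\Sigma$ be the image of a connected closed minimal hypersurface.
Let $E$ be the intersection of all members whose closures contain $\Sigma$.
By the density estimate, $\Sigma\subset\bar E$.

Choose strictly smaller members $E_i\to E$.
If $\Sigma\subset\Int E$, then the density estimate gives $\Sigma\subset\Int E_i$ for large $i$, contrary to the choice of $E$.
So $\Sigma$ touches $\partial E$ from one side.
By the strong maximum principle, $\Sigma$ is a leaf.

Now consider points $x_i\to x$ and the leaves $L_i\subset\partial E_i$ and $L$ through them.
Pass to a subsequence such that $E_i\to E$.
Then $L$ is a component of $\partial E$, and $\partial E_i\to\partial E$ smoothly.

If $L$ is compact, then for large $i$ the boundary $\partial E_i$ meets a fixed thin neighborhood of $L$ exactly in $L_i$, which is a graph over $L$.
Each of $L$ and $L_i$ is a competitor for the other, so they have the same area.
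Conversely, if all $L_i$ have area $a<\infty$, then $L$ has area at most $a$, and so it is compact.
Therefore the union of the compact leaves of a given area is open and closed.

Hence if one leaf is compact, then all are, and $X$ is a topological fiber bundle over a connected 1-manifold.
The base is not a circle, since a closed manifold has no minimizers except $\varnothing$ and itself.
\end{proof}

\section{Two sides from one side}

Let $F$ be a region of finite perimeter; its volume may be infinite.
A region $E\subset F$ is \emph{outward minimizing in $F$} if $P(E)\le P(G)$ whenever $E\subset G\subset F$.
In particular, $P(E)\le P(F)$.

\begin{keylemma}\label{lem:key}
Suppose that $X$ has bounded geometry and none of its pointed limits has a minimizing foliation.
Then there are $\delta>0$ and $C_0$ such that every region $F$ of finite perimeter contains a region $E$ with the following properties:
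\begin{enumerate}
\item[(i)] $|F\setminus E|\le C_0\cdot P(F)$;
\item[(ii)] $E$ is outward minimizing in $F$;
\item[(iii)] $P(G)\ge P(E)$ whenever $G\subset E$ and $|E\setminus G|<\delta$.
\end{enumerate}
\end{keylemma}

\begin{proof}[Proof of \ref{thm:main+}(a) modulo the key lemma]
Apply the lemma to $F$, and let $E$ be the result.
Apply it again to $X\setminus E$, and write the result as $X\setminus D$.
Then $D\supset E$,
\[P(D)\le P(E)\le P(F),\quad\text{and}\quad |D\sd F|\le|F\setminus E|+|D\setminus E|\le 2C_0\cdot P(F).\]
After passing to complements, (ii) and (iii) for the second application say that
\begin{align}
P(G)&\ge P(D)\quad\text{if }E\subset G\subset D,\label{eq:in}\\
P(G)&\ge P(D)\quad\text{if }G\supset D\text{ and }|G\setminus D|<\delta.\label{eq:out}
\end{align}

Suppose $|G\sd D|<\delta$, and set $H=G\cap D$.
We have $P(H\cap E)\ge P(E)$ by (iii), and $P(H\cup E)\ge P(D)$ by \eqref{eq:in}.
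So \eqref{eq:sub} gives $P(H)\ge P(D)$.
Using \eqref{eq:sub} once more, together with \eqref{eq:out}, we get
\[P(G)\ge P(H)+P(G\cup D)-P(D)\ge P(D).\]

It remains to check that $D$ is bounded.
Choose $\rho$ so that all balls of radius $\rho$ have volume less than $\delta$; then $D$ has zero excess in each of them.
By the density estimate, $|D\cap B(x,2\rho)|$ is bounded away from zero for $x\in\bar D$.
Since $|D|<\infty$, the set $\bar D$ is bounded.
\end{proof}

\section{Summing the excess}

The next observation bounds the total excess of a nested family.
The point is that each ball may use its own member.

\begin{observation}\label{obs:excess}
Let $F$ be a region of finite perimeter, and let $\cE$ be a nested family of regions that are outward minimizing in $F$.
Then
\[\sum_{j=1}^m\ex(E_j,B_j)\le 2\cdot P(F)\]
for any disjoint balls $B_1,\dots,B_m$ and any $E_1,\dots,E_m\in\cE$.
\end{observation}

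\begin{proof}
Renumber so that $F=E_0\supset E_1\supset\dots\supset E_m$.
If $G\subset F$, then $P(G\cup E_j)\ge P(E_j)$, and \eqref{eq:sub} gives
\begin{equation}\label{eq:cut}
P(G\cap E_j)\le P(G).
\end{equation}

Choose any regions $G_j$ with $G_j\sd E_j\Subset B_j$.
By \eqref{eq:sub},
\[P(E_j)-P(G_j)\le a_j+b_j,\]
where
\[a_j=P(E_j)-P(E_j\cap G_j)\quad\text{and}\quad b_j=P(E_j)-P(E_j\cup G_j).\]
It suffices to show that $\sum a_j\le P(F)$ and $\sum b_j\le P(F)$.

Set $S_0=\varnothing$ and $S_j=S_{j-1}\cup(E_j\setminus G_j)$.
The set $S_{j-1}$ does not meet $B_j$, and $E_j\setminus G_j\Subset B_j$.
Since perimeter is local,
\[a_j=P(E_j\setminus S_{j-1})-P(E_j\setminus S_j).\]
Applying \eqref{eq:cut} to $G=E_{j-1}\setminus S_{j-1}$, we obtain
\[a_j\le P(E_{j-1}\setminus S_{j-1})-P(E_j\setminus S_j).\]
The right-hand sides telescope, and $\sum a_j\le P(F)$.

Now set $H=E_j\cup G_j$.
The region $H\cap F$ lies between $E_j$ and $F$, so $P(H\cap F)\ge P(E_j)$.
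The region $H\cup F$ agrees with $F$ outside a compact subset of $B_j$, so $P(H\cup F)\ge P(F)-P(F,B_j)$.
By \eqref{eq:sub}, $P(H)\ge P(E_j)-P(F,B_j)$.
Thus $b_j\le P(F,B_j)$, and $\sum b_j\le P(F)$.
\end{proof}

\section{Proof of the key lemma}

\noindent\textit{Choice of constants.}
Consider a sequence of regions $E_0\supset E_1\supset\cdots$, and set $W=E_0\setminus\bigcap_kE_k$.
Say that the sequence \emph{$\delta$-sweeps} a ball $B$ if
\[|B\setminus W|\le\delta,\qquad |E_k\setminus E_{k+1}|\le\delta,\qquad\text{and}\qquad\ex(E_k,B)\le\delta\]
for all $k$.
We claim that there are $R$ and $\delta>0$ such that no ball of radius $R$ can be $\delta$-swept.

Otherwise, for each $i$, some ball $B(p_i,i)$ is $\tfrac1i$-swept by a sequence $\cE_i$.
For any ball $B\subset B(p_i,i)$, and indeed for any open subset, the volume $|E_k\cap B|$ starts at $|B|-\tfrac1i$ or above, decreases in steps of at most $\tfrac1i$, and has limit at most $\tfrac1i$.
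So it comes within $\tfrac2i$ of $\tfrac12|B|$.
Pass to a pointed limit of $(X,p_i)$ and apply \ref{lem:limit} to the families $\cE_i$.
We get a minimizing foliation of the limit, a contradiction.

Fix such $R$ and $\delta$.
Cover $X$ by the balls $B_j$ of radius $R$ centered at the points of a maximal $R$-separated set.
By bounded geometry, their volumes are at most some $v$, and the balls $2B_j$ can be split into finitely many, say $N$, families of disjoint balls.
Let $c$ be the constant in \eqref{eq:poincare}.

\medskip\noindent\textit{Shrinking.}
Set $E_0=F$.
Given $E_k$, let $E_{k+1}$ minimize the perimeter among the regions $G$ such that
\[G\subset E_k\quad\text{and}\quad|E_k\setminus G|\le\delta.\]
These conditions pass to limits, so the minimum is attained.
Note that $P(E_{k+1})\le P(E_k)$.

Every $E_k$ is outward minimizing in $F$.
Indeed, suppose this holds for $E_k$, and let $E_{k+1}\subset G\subset F$.
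The region $G\cap E_k$ competes with $E_{k+1}$, so by \eqref{eq:cut},
\[P(E_{k+1})\le P(G\cap E_k)\le P(G).\]

Set $E=\bigcap_kE_k$.
By lower semicontinuity, $P(E)\le P(E_k)$ for all $k$.
If $E\subset G\subset F$, then $G\cap E_k\to E$ and $P(G\cap E_k)\le P(G)$.
Hence $P(E)\le P(G)$, which proves (ii).

\medskip\noindent\textit{Swept volume.}
Let $W=F\setminus E$.
By \eqref{eq:sub}, $P(W)\le P(F)+P(E)\le2\cdot P(F)$.
Our sequence $\delta$-sweeps none of the balls $B_j$.
Therefore each $B_j$ has one of two properties:
either $\ex(E_k,B_j)>\delta$ for some $k$, or $|B_j\setminus W|>\delta$.

By \ref{obs:excess}, each of the $N$ families has at most $2\cdot P(F)/\delta$ balls with the first property.
So these balls have total volume at most $2Nv\cdot P(F)/\delta$.

For a ball with the second property, \eqref{eq:poincare} gives
\[|B_j\cap W|\le\frac v\delta\cdot\min\{\,|B_j\cap W|,\ |B_j\setminus W|\,\}\le\frac{vc}\delta\cdot P(W,2B_j).\]
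Since $\sum_jP(W,2B_j)\le N\cdot P(W)$, we conclude that
\[|W|\le\frac{2Nv(1+c)}\delta\cdot P(F).\]
This proves (i).

In particular, $|W|<\infty$, and so $|E_k\setminus E|\to0$.
Let $G\subset E$ and $|E\setminus G|<\delta$.
For large $k$, the region $G$ competes with $E_{k+1}$.
Hence $P(G)\ge P(E_{k+1})\ge P(E)$, which proves (iii).
\qed

\section{Proof of the corollary}

Since $\Gamma$ is not virtually cyclic, $X$ does not have two ends.
By \ref{thm:main+}(b), no minimizing foliation of $X$ has a compact leaf.
So, by \ref{thm:main}, $X$ contains a closed minimal hypersurface if and only if it has no minimizing foliation at all.

\medskip\noindent\textit{Exhaustion.}
Choose bounded regions $F_i$ with $P(F_i)/|F_i|\to0$.
By \ref{thm:main+}(a), there are $\delta$-pinned sets $D_i$ with $P(D_i)/|D_i|\to0$.
By the density estimate, for each $R$ the $R$-neighborhood of $\partial D_i$ has volume at most $C_R\cdot P(D_i)$, where $C_R$ does not depend on $i$.
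So $D_i$ contains a ball of radius $R$ for all large $i$.
Use deck transformations to move the centers of these balls into a compact set.
A subsequence of the moved sets is increasing and exhausts $X$; this proves (a).

\medskip\noindent\textit{Openness and density.}
Suppose that $g_i\to g$ uniformly on $M$ and each $(X,g_i)$ has a minimizing foliation.
These foliations have no gaps, so \ref{lem:limit} applies to them.
Thus $(X,g)$ has a minimizing foliation, which proves openness.

After a $C^0$-small change, any metric takes the form $dt^2+f(t)^2\cdot ds^2$ in a tiny ball, where $ds^2$ is the round metric and $f(t)/t$ is close to 1.
We can choose $f$ to have a critical point.
The corresponding sphere is totally geodesic and lifts to $X$; this proves (b).

\medskip\noindent\textit{Betti numbers.}
Suppose that $X$ has a minimizing foliation $\cE$.
We have to show that all $\ell^2$-Betti numbers of the cover vanish; their alternating sum is $\chi(M)$.
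The argument matches simplices of a nerve, as in the Morse theory of \v{C}ech complexes \cite{bauer-edelsbrunner}.

Let $E\in\cE$ and $x\in\partial E$.
Write $\partial E$ as a graph in normal coordinates at $x$, and subtract the graphing function from the last coordinate.
We get a \emph{flat chart}, in which $E$ is a half-space.
These charts have uniform size and uniform $C^2$-bounds.
So we can fix $r>0$, much smaller than the convexity radius of $M$, such that all balls of radius $r$ in $B(x,10r)$ are strictly convex in the flat chart.

Cover $M$ by finitely many balls of radius $r$, and let $Y$ be the nerve of the lifted cover of $X$.
The group $\Gamma$ acts freely on $Y$ with finite quotient, and $Y$ is equivariantly homotopy equivalent to $X$.
Given a simplex $\sigma$ of $Y$, let $K_\sigma$ be the intersection of the closures of its balls.

The nonempty sets $K_\sigma\cap\bar E$, where $E\in\cE$, are compact and nested.
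So they have a common point, say $x_\sigma$.
We claim that
\begin{equation}\label{eq:lowest}
K_\sigma\cap\bar E=\{x_\sigma\}\quad\text{for every $E\in\cE$ with $x_\sigma\in\partial E$.}
\end{equation}
Assume that $y\in K_\sigma\cap\Int E$, and choose $E'\in\cE$ with $y\in\partial E'$.
Then $E'\subset E$ and $x_\sigma\in\bar E'$; hence $x_\sigma\in\partial E'$.
In the flat chart of $E'$, the segment from $x_\sigma$ to $y$ lies in $\partial E'$.
So $y$ belongs to the leaf through $x_\sigma$, which lies in $\partial E$, a contradiction.
Thus $K_\sigma$ misses $\Int E$, and \eqref{eq:lowest} follows from strict convexity.
In particular, $x_\sigma$ is unique.

Write $x\prec y$ if $x\in\bar E$ and $y\notin\bar E$ for some $E\in\cE$.
Since $\cE$ is nested, this is a strict partial order.
If $\tau$ is a face of $\sigma$, then $K_\tau\supset K_\sigma$; by \eqref{eq:lowest}, either $x_\tau=x_\sigma$ or $x_\tau\prec x_\sigma$.

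Let $Z\subset Y$ be the nerve of a finite subcollection of the balls.
List the points $x_\sigma$, $\sigma\in Z$, in an order compatible with $\prec$.
This gives a filtration of $Z$ by subcomplexes; at the point $x$ we add the set of simplices
\[S_x=\{\,\sigma\in Z: x_\sigma=x\,\}.\]

Suppose that $x$ lies in a ball $B$ that is a vertex of $Z$.
We claim that $S_x$ is preserved by adding and by removing the vertex $B$.
Fix $\sigma\in S_x$ and $E\in\cE$ with $x\in\partial E$.
Since $x\in K_\sigma\cap B$, the set $\sigma\cup\{B\}$ is a simplex, and by \eqref{eq:lowest} it belongs to $S_x$.
Further, $\sigma\ne\{B\}$, since $x$ is a boundary point of $K_\sigma$.
If $K_{\sigma\setminus\{B\}}\cap\bar E$ contained a point $y\ne x$, then it would contain the segment from $x$ to $y$ in the flat chart.
The initial part of this segment lies in $B$, contrary to \eqref{eq:lowest}.
So $\sigma\setminus\{B\}\in S_x$, as claimed.

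For such $x$, coning with $B$ contracts the relative chain complex spanned by $S_x$; so this step of the filtration does not change the homology.
Therefore the sum of the Betti numbers of $Z$ is at most the number of simplices $\sigma\in Z$ for which $x_\sigma$ lies in no ball of $Z$.
The vertices of each such simplex are adjacent to a vertex of $Y$ outside $Z$.

Finally, fix one lift of each ball of the cover of $M$.
Let $Z_i$ be the nerve of the translates of these lifts by the sets $\Phi_i$ of a F{\o}lner exhaustion of $\Gamma$.
We have just shown that $b_k(Z_i)/\#\Phi_i\to0$ for all $k$.
By the approximation theorem of J\'ozef Dodziuk and Varghese Mathai \cite{dodziuk-mathai}, these normalized Betti numbers converge to the $\ell^2$-Betti numbers of the cover.
This proves (c).
\qed

\section{Other cases}

The proof of \ref{thm:main+}(a) works in every dimension.
For $n\ge8$, it shows that an infinite amenable cover has a nonempty pinned set or a minimizing foliation.
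In both cases the boundaries may have singular sets of dimension up to $n-8$.

Theorem~\ref{thm:main} also holds for smooth quasiperiodic metrics on $\RR^n$, $2\le n\le7$.
Here large Euclidean balls have small ratio of perimeter to volume.
Moreover, $X$ is a pointed limit of each of its pointed limits; so by \ref{lem:limit}, if one of them has a minimizing foliation, then so does $X$.

One cannot ask the nested family in \ref{thm:main} to be $\Gamma$-invariant.
Indeed, the nontrivial minimizers in Euclidean $\RR^3$ are half-spaces, and nested half-spaces have the same outer normal.
But the holonomy of the flat Hantzsche--Wendt manifold fixes no nonzero vector.
We do not know whether the family can always be chosen invariant under a subgroup of finite index.

Our argument says nothing about nonamenable covers.
They satisfy a linear isoperimetric inequality, so the conclusion of \ref{thm:main+}(a) holds with $D=\varnothing$.
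Hyperbolic surfaces show that \ref{cor:main}(c) fails without amenability.

\end{document}
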